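\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{fact}[theo]{Fact}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}

\title{Model theory of Bernoulli shifts over free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
All nontrivial Bernoulli shifts over a free group are elementarily
equivalent, although entropy distinguishes them up to isomorphism.
In fact each of them can be turned into any other by changing the
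generators on a set of arbitrarily small measure. A Gaussian action of a
free group of finite rank at least two has this same theory exactly when
its representation is tempered. For an arbitrary countable group we prove
a dichotomy: either all Bernoulli shifts are approximately conjugate, or
approximately conjugate Bernoulli shifts are isomorphic. The first case
includes surface groups and groups with infinitely many ends.
\end{abstract}

\maketitle

\section{Introduction}

This paper has two starting points. The first is the theorem of Berenstein
and Henson \cite{BH} that all measure algebras with an aperiodic
automorphism have the same theory. The reason is Rokhlin's lemma: two
aperiodic transformations become isomorphic once one of them is changed on
a small set. In particular entropy, which serves in \cite{BH} as a rank on
types, cannot be read from the theory of a transformation. The argument
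extends to hyperfinite actions of countable groups \cite{Gi}.

The second is Bowen's theorem \cite{Bo1} that Bernoulli shifts over a
nonabelian free group are classified by the entropy of the base. These
actions have a spectral gap, so they admit no Rokhlin towers, and their
theories do not eliminate quantifiers. It is therefore conceivable that
some sentence tells the $2$-shift from the $3$-shift. Whether this happens
is the analogue for Bernoulli shifts of Tarski's problem on free groups of
different ranks. We show that it does not happen. All nontrivial Bernoulli
shifts over a free group have the same theory, and the inclusion of one as
a direct factor of another, with Bernoulli complement, is elementary. What
we prove is stronger: the conclusion drawn from Rokhlin's lemma still
holds for these actions. After changing the generators of the $2$-shift on
a set of arbitrarily small measure, one obtains the $3$-shift.

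Previously it was known that Bernoulli shifts satisfy the same
existential sentences; this is part of the theorem of Ab\'ert and Weiss
\cite{AW}. Most work on complete theories of actions of nonamenable groups
concerns existentially closed actions \cite{BHI,GST} or distal ones
\cite{IT}, and Bernoulli shifts over nonabelian free groups are neither. In
ergodic theory, the closest results are Bowen's theorems that Bernoulli
shifts over a nonabelian free group are orbit equivalent \cite{Bo3} and
factor onto each other \cite{Bo4}. These do not compare the theories of
the actions. We know of no earlier example of a finitely generated
nonamenable group with two nonisomorphic, elementarily equivalent
Bernoulli shifts.

The idea of the proof is as follows. Spend a little of the entropy on
deleting a sparse random set of vertices from the Cayley tree. Most
vertices still lie in infinite, nonamenable components. However, infinite
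branches of the tree hang from each component, and the labels on these
branches can be shared out so that every vertex of the component receives
infinitely many. Seen from inside one component, every Bernoulli shift
thus has an atomless base.

Section two fixes notation and recalls the results on Bernoulli shifts
that we use. In section three we isolate the subrelations for which the
labels can be shared out, and connect them with the approximations of
equivalence relations studied by Gaboriau and Tucker-Drob \cite{GT}.

The main theorem, Theorem \ref{main}, is proved in section four. It
applies to all finitely generated groups with more than one end, and to
surface groups.

In section five we determine which Gaussian actions of a free group have
the theory of the Bernoulli shifts: they are those that come from
tempered representations. Here the cuts have to be found inside the
Gaussian field itself, and von Neumann dimension takes the place of
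counting.

In section six we show that this theory is not model complete, and we use
entropy to show that it has only trivial principal types.

The last section treats arbitrary countable groups. We show that the
hypothesis of the main theorem is exactly what approximate conjugacy
requires, at least for sofic groups. It fails for Kazhdan groups, and for
those we leave the question of elementary equivalence open.

\section{Actions, Bernoulli shifts and approximate conjugacy}

Throughout, $\Gamma$ is a countably infinite group. An \emph{action} is a
measure preserving action of $\Gamma$ on a standard probability space. We
write $\mu$ for the measure and neglect null sets. To an action $X$ we
attach the metric structure $M_X$, consisting of the measure algebra of
$X$ with its Boolean operations, its measure, and a function symbol for
each $g\in\Gamma$. We use continuous logic as in \cite{BBHU}; elementary
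equivalence is then the same as in the approximate semantics of
\cite{BH}. We write $X\equiv Y$ for $M_X\equiv M_Y$.

\begin{defi}
Let $F\subset\Gamma$ be finite and let $\epsilon>0$. An
\emph{$(F,\epsilon)$-conjugacy} from $X$ to $Y$ is an isomorphism of
probability spaces $\Psi\colon X\to Y$ such that
\[
\mu\{x:\Psi(gx)\neq g\Psi(x)\}<\epsilon\qquad\text{for all } g\in F.
\]
If there is one for all $F$ and $\epsilon$, then $X$ and $Y$ are
\emph{approximately conjugate}, and we write $X\approx Y$.
\end{defi}

This is an equivalence relation.

\begin{lema}\label{ultra}
Let $F_n$ increase to $\Gamma$, and let $\Psi_n\colon X\to Y$ be an
$(F_n,1/n)$-conjugacy for each $n$.
\begin{enumerate}
\item $M_X^{\mathcal U}\cong M_Y^{\mathcal U}$ for every nonprincipal
ultrafilter $\mathcal U$ on $\N$. In particular $X\equiv Y$.
\item If $\iota\colon M_X\to M_Y$ satisfies $\Psi_n(a)\to\iota(a)$ for
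all $a\in M_X$, then $\iota$ is elementary.
\end{enumerate}
\end{lema}

\begin{proof}
For $g\in F_n$ and any event $a$ we have
$\mu(\Psi_n(ga)\triangle g\Psi_n(a))\leq 2/n$. Hence
$(a_n)\mapsto(\Psi_n(a_n))$ is an isomorphism of the ultrapowers. In case
(2) it sends the constant sequence $a$ to the constant sequence
$\iota(a)$, and the diagonal embeddings are elementary.
\end{proof}

Let $K$ be a standard probability space that is not concentrated on one
point. The \emph{Bernoulli shift} with base $K$ is $K^\Gamma$, with the
product measure and the action $(g\omega)(h)=\omega(hg)$. It is free and
ergodic. All bases below are nontrivial in this sense. We write
$H(K)\in(0,\infty]$ for the Shannon entropy of $K$.

\begin{fact}\label{facts}
Let $K$ and $L$ be bases.
\begin{enumerate}
\item If $H(K)=H(L)$, then $K^\Gamma\cong L^\Gamma$ \cite{Se1}.
\item If $\Gamma$ is sofic and $K^\Gamma\cong L^\Gamma$, then
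$H(K)=H(L)$ \cite{Bo2,KL}.
\item If $\Gamma$ is nonamenable, then $K^\Gamma$ factors onto
$L^\Gamma$ \cite{Bo4}.
\end{enumerate}
\end{fact}

For groups containing $\Z$, part (1) goes back to Ornstein and Stepin. It
allows us to write $B_h$ for the Bernoulli shift whose base has entropy
$h$, and it gives $B_h\times B_{h'}\cong B_{h+h'}$.

\section{Thin subrelations}

Let $Z$ be a free ergodic action and let $R$ be its orbit equivalence
relation. A \emph{subrelation} is a Borel equivalence relation
$S\subset R$. If $A\subset Z$ is $S$-invariant, the number of $S$-classes
contained in $A\cap\Gamma z$ is an invariant function of $z$. We denote
its almost sure value by $n_A$.

\begin{defi}
A subrelation $S$ is \emph{thin} if $n_A=\infty$ for every $S$-invariant
set $A$ of positive measure. It is \emph{$(F,\epsilon)$-large} if
$\mu\{z:(z,gz)\notin S\}<\epsilon$ for all $g\in F$.

Following \cite{GT}, we call $Z$ \emph{approximable} if $R$ is the union
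of an increasing sequence of subrelations, none of which has the same
restriction as $R$ to a set of positive measure.
\end{defi}

\begin{lema}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item $Z$ is approximable.
\item For all $F,\epsilon$ there is a thin $(F,\epsilon)$-large
subrelation.
\item For all $F,\epsilon$ there is an $(F,\epsilon)$-large subrelation
that agrees with $R$ on no set of positive measure.
\end{enumerate}
Moreover, every ergodic extension of an approximable action is
approximable.
\end{lema}

\begin{proof}
(1)$\Rightarrow$(2). Let $S_n$ increase to $R$ as in the definition. Then
$S_n$ is eventually $(F,\epsilon)$-large. Suppose $A$ is $S_n$-invariant,
$\mu(A)>0$ and $n_A<\infty$. For almost every $z$ there is a least
$m\geq n$ such that $A\cap\Gamma z$ lies in one $S_m$-class. By
ergodicity $m$ is constant, so $S_m$ agrees with $R$ on $A$, a
contradiction.

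(2)$\Rightarrow$(3). If $S$ agrees with $R$ on a set of positive measure,
the $S$-saturation $A$ of that set has $n_A=1$.

(3)$\Rightarrow$(1). Let $F_n$ increase to $\Gamma$ and let $S_n$ be as
in (3) for $(F_n,2^{-n})$. The relations $\bigcap_{n\geq m}S_n$ increase
to $R$ by the Borel--Cantelli lemma, and none agrees with $R$ on a set of
positive measure.

Now let $Y\to Z$ be an ergodic extension, with fiber measures $\mu_z$, and
let $S$ be thin. Relate $y$ to $gy$ when the image $z$ of $y$ satisfies
$(z,gz)\in S$. This relation is as large as $S$. Let $A\subset Y$ be
invariant under it and of positive measure. The function $f(z)=\mu_z(A)$
is constant on $S$-classes, and its sum over the classes in an orbit is
$n_A$. For small $c>0$ the set $\{f>c\}$ has positive measure, so it
contains infinitely many classes of almost every orbit. Thus
$n_A=\infty$.
\end{proof}

\begin{lema}\label{criterion}
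Suppose that for every $N$ there are $g_1,\dots,g_N\in\Gamma$ such that
$\mu\{z:(g_iz,g_jz)\in S\}\leq 1/N$ for $i\neq j$. Then $S$ is thin.
\end{lema}

\begin{proof}
The expected number of pairs $(i,j)$ with $(g_iz,g_jz)\in S$ is at most
$2N$. If $A$ is $S$-invariant with $0<n_A<\infty$, the Cauchy--Schwarz
inequality shows that it is at least $(N\mu(A))^2/n_A$. This is impossible
for large $N$.
\end{proof}

\begin{prop}\label{examples}
If one Bernoulli shift over $\Gamma$ is approximable, then all are. This
is the case if
\begin{enumerate}
\item $\Gamma$ is finitely generated and has more than one end, or
\item the orbit relation of $B_\infty$ is treeable, or
\item $\Gamma$ is not finitely generated.
\end{enumerate}
\end{prop}

\begin{proof}
If $\Gamma$ is amenable, every orbit relation is an increasing union of
finite subrelations \cite{OW1}, so all Bernoulli shifts are approximable.
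Otherwise the first assertion follows from Fact \ref{facts}(3) and Lemma
\ref{equiv}. In each of the three cases we find large subrelations of
$B_\infty$ to which Lemma \ref{criterion} applies.

(1) Fix a finite symmetric generating set $\Sigma$ and $\delta>0$. Call
$z\in[0,1]^\Gamma$ \emph{open} if $z(1)\geq\delta$, and let $S$ be
generated by the pairs $(z,sz)$, $s\in\Sigma$, with both points open. It
is $(F,\epsilon)$-large when $\delta$ is small.

By Stallings' theorem \cite{St}, $\Gamma$ acts on a tree with finite edge
stabilizers and with a hyperbolic element $\gamma$. Fix a vertex $o$. For
an edge $e$ let $D_e$ be the set of $g$ such that $ge$ lies on
$[o,s^{-1}o]$ for some $s\in\Sigma$. These sets have size at most some
constant $c$, and each $g$ lies in boundedly many of them. Any sequence
$g_0,\dots,g_k$ with $g_{l+1}\in\Sigma g_l$ meets $D_e$ for every edge
$e$ of $[g_0^{-1}o,g_k^{-1}o]$. So, given $m$, if $|i-j|$ is large then
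all such sequences from $\gamma^i$ to $\gamma^j$ meet the same $m$
disjoint sets $D_e$. In that case
\[
\mu\{z:(\gamma^iz,\gamma^jz)\in S\}\leq(1-\delta^c)^m .
\]
Widely spaced powers of $\gamma$ therefore satisfy Lemma \ref{criterion}.

(2) Write $B_\infty$ as $B_\infty\times[0,1]^\Gamma$. Pull back a treeing
from the first factor, and use the second to define open points. Let $S$
be generated by the edges $(z,gz)$ of the treeing with both ends open and
$g$ in a finite symmetric set $F'$. It is $(F,\epsilon)$-large if $F'$ is
large and $\delta$ is small. If $g$ is not a product of at most $k$
elements of $F'$, then $(z,gz)\in S$ requires a prescribed path of more
than $k$ points to be open. Hence $\mu\{z:(z,gz)\in S\}\to0$ as
$g\to\infty$.

(3) Let $S$ be the orbit relation of $\langle F\rangle$, which has
infinite index, and take the $g_i$ in distinct right cosets.
\end{proof}

Free groups of finite rank fall under (1). Infinite surface groups and
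elementarily free groups fall under (2), since all their free actions are
treeable \cite{CGMT}.

The next lemma shares out each orbit among the points of any one class.
It is a form of the familiar fact that a Bernoulli shift has infinite
entropy for a subgroup of infinite index; restrictions of Bernoulli
extensions to subrelations also appear in \cite{BHoI}.

\begin{lema}\label{share}
Let $S$ be thin. There are measurable maps $f_n\colon Z\to Z$, $n\in\N$,
such that for almost every $z$ the map $(y,n)\mapsto f_n(y)$ is a
bijection from $[z]_S\times\N$ onto $\Gamma z$.
\end{lema}

\begin{proof}
Enumerate $\Gamma$ as $g_0,g_1,\dots$ and put
\[
E=\{(g_kz,k): z\in Z,\ k\in\N,\ (g_jz,g_kz)\notin S
\text{ for all } j<k\}\subset Z\times\N .
\]
For each $S$-class $C$, the map $(y,k)\mapsto g_k^{-1}y$ is a bijection
from $E\cap(C\times\N)$ onto the orbit containing $C$. Give $Z\times\N$
the product of $\mu$ and counting measure. If $A$ is $S$-invariant, then
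$E\cap(A\times\N)$ has measure $n_A$. So $E$ has infinite measure over
every $S$-invariant set of positive measure.

Call a measurable partial injection of $Z\times\N$ \emph{admissible} if it
moves first coordinates within their $S$-classes. Such maps preserve
measure. It suffices to find an admissible bijection from $Z\times\N$
onto $E$.

First we embed $Z\times\{0\}$. Run through the pairs
$(g,k)\in\Gamma\times\N$ in some order. At step $(g,k)$, match each
unmatched point $(y,0)$ with $(gy,k)$, provided that $(y,gy)\in S$ and
that $(gy,k)$ is an unmatched point of $E$. Let $A$ be the $S$-saturation
of the set of $y$ such that $(y,0)$ is never matched. Every point of $E$
over $A$ has been matched, so this part of $E$ has measure at most $1$.
Hence $A$ is null.

The unused part of $E$ still has infinite measure over every
$S$-invariant set of positive measure. Repeating the construction gives an
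admissible injection $Z\times\N\to E$. The inclusion $E\to Z\times\N$ is
also admissible, and the Schr\"oder--Bernstein construction gives the
required bijection.
\end{proof}

\section{The theory of Bernoulli shifts}

\begin{theo}\label{relative}
Let $Z$ be a free ergodic approximable action and let $K,L$ be bases.
Then $Z\times K^\Gamma\approx Z\times L^\Gamma$, and the natural embedding
\[
\iota\colon M_{Z\times K^\Gamma}\to M_{Z\times(K\times L)^\Gamma}
\]
is elementary.
\end{theo}

\begin{proof}
Since $Z$ is free, we can view a point $(z,\omega)$ of $Z\times K^\Gamma$
as a pair $(z,\ell)$, where $\ell\colon\Gamma z\to K$ is the labeling
$\ell(hz)=\omega(h)$. Given $z$, the labels are independent with law $K$.
In these terms the action is $g(z,\ell)=(gz,\ell)$.

Let $S$ be thin and $(F,\epsilon)$-large, and let $f_n$ be as in Lemma
\ref{share}. The spaces $K^\N$ and $L^\N$ are standard and atomless, so
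there is an isomorphism $\theta\colon K^\N\to L^\N$. Define
$\Psi(z,\ell)=(z,\ell')$, where $\ell'\colon\Gamma z\to L$ is determined
by
\[
\big(\ell'(f_n(y))\big)_{n\in\N}
=\theta\Big(\big(\ell(f_n(y))\big)_{n\in\N}\Big)
\qquad\text{for all } y\in[z]_S .
\]
For fixed $z$, the sets $\{f_n(y):n\in\N\}$ with $y\in[z]_S$ partition
$\Gamma z$, and $\theta$ is applied to each of them separately. So $\Psi$
is an isomorphism of probability spaces. The labeling $\ell'$ depends only
on $\ell$ and on the class $[z]_S$. Therefore
$\Psi(gz,\ell)=g\Psi(z,\ell)$ whenever $(z,gz)\in S$, and $\Psi$ is an
$(F,\epsilon)$-conjugacy.

For the second assertion, use $K\times L$ in place of $L$. For each $m$
choose an isomorphism $\theta_m\colon K^\N\to(K\times L)^\N$ that keeps
the $K$-coordinates of the first $m$ entries. This is possible because the
remaining coordinates form an atomless space on both sides. Let $\Psi^m$
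be the resulting $(F,\epsilon)$-conjugacy. For a fixed $h\in\Gamma$, it
preserves the $K$-label of $hz$ unless $hz=f_n(y)$ with $y\in[z]_S$ and
$n\geq m$. The probability of this exception tends to $0$ with $m$. Hence
$\Psi^m(a)\to\iota(a)$ for all events $a$ that depend on $z$ and finitely
many labels, and then for all $a$ by density. Since the measure algebra
is separable, a diagonal choice of $F$, $\epsilon$ and $m$ gives a
sequence as in Lemma \ref{ultra}(2).
\end{proof}

\begin{theo}\label{main}
Suppose that the Bernoulli shifts over $\Gamma$ are approximable. For
example, $\Gamma$ may be a nontrivial free group, an infinite surface
group, or a finitely generated group with infinitely many ends. Then for
all bases $K$ and $L$:
\begin{enumerate}
\item $K^\Gamma$ and $L^\Gamma$ are approximately conjugate;
\item they have isomorphic ultrapowers, and so are elementarily
equivalent;
\item $M_{K^\Gamma}$ is an elementary substructure of
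$M_{K^\Gamma\times L^\Gamma}$.
\end{enumerate}
\end{theo}

\begin{proof}
Choose $0<h<\min(H(K),H(L))$ and let $Z=B_h$. By Fact \ref{facts}(1) there
are bases $K'$ and $L'$ such that $K^\Gamma\cong Z\times K'^\Gamma$ and
$L^\Gamma\cong Z\times L'^\Gamma$. Theorem \ref{relative} for $K',L'$
gives (1), and (2) follows by Lemma \ref{ultra}. Theorem \ref{relative}
for $K',L$ gives (3).
\end{proof}

\section{Gaussian actions}

In this section and the next, $\Gamma=\F_r$ with $2\leq r<\infty$, and
$T_B$ is the common theory of its Bernoulli shifts. We write $|g|$ for
word length and $\lambda$ for the regular representation.

Let $\pi$ be an orthogonal representation of $\Gamma$ on a nonzero
separable real Hilbert space $H_\pi$. The \emph{Gaussian action} $X_\pi$
is generated by a centered Gaussian process $(\xi(w))_{w\in H_\pi}$ with
covariance $\langle w,w'\rangle$, such that
$\xi(w)(g^{-1}x)=\xi(\pi(g)w)(x)$. Thus $X_\lambda\cong B_\infty$. We call
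$\pi$ \emph{tempered} if its complexification is weakly contained in the
regular representation.

\begin{theo}\label{gauss}
The following are equivalent.
\begin{enumerate}
\item $\pi$ is tempered.
\item $X_\pi$ is approximately conjugate to the Bernoulli shifts.
\item $M_{X_\pi}\models T_B$.
\end{enumerate}
\end{theo}

Until the proof of the theorem, $\pi$ is assumed to be tempered. We need
two classical facts.

\begin{fact}\label{tempered}
Let $\sigma$ be a nonzero tempered orthogonal representation.
\begin{enumerate}
\item $\sum_{|g|=n}\langle\sigma(g)u,w\rangle^2\leq(n+1)^2\|u\|^2\|w\|^2$
for all $u,w$ and $n$.
\item There are unit vectors $w_k$ for $\sigma\oplus\sigma$ such that
$\langle(\sigma\oplus\sigma)(g)w_k,w_k\rangle\to0$ for every $g\neq1$.
\end{enumerate}
\end{fact}

Part (1) is Haagerup's inequality \cite{Ha}. For (2), the algebra
$C^*_r(\Gamma)$ is simple \cite{Po}, so the complexification of $\sigma$
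represents it faithfully and without nonzero compact operators. By Glimm's
lemma \cite[Lemma 1.4.11]{BO}, the canonical trace is then a limit of
vector states; take real parts.

By (2), $\pi$ is faithful. By Baire's theorem we can fix a unit vector $v$
with $\pi(g)v\neq v$ for all $g\neq1$. The values $\xi(\pi(g)v)$,
$g\in\Gamma$, are then almost surely distinct. Given a Borel set
$E\subset\R$, call $g$ \emph{open} for $x$ if $\xi(\pi(g)v)(x)\notin E$.
In the Cayley tree with edges $(g,gs)$, let $C(x)$ consist of $1$ and of
all $g$ such that every vertex of $[1,g]$ is open. Put
\[
p_n=\max_{|g|=n}\mu\{x:g\in C(x)\}.
\]
The next proof uses the random coloring idea of \cite{AW}.

\begin{lema}\label{cuts}
There are sets $E$ of arbitrarily small Gaussian measure for which
$\sum_np_n(n+1)^2<\infty$.
\end{lema}

\begin{proof}
Fix $j$ and put $\delta=2^{-j/2}$. Divide $\R$ into intervals of length
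$1/N$, and let $E_j$ contain each interval independently with probability
$\delta$. For $|g|=2^j$, let $q_g$ be the measure of the set of $x$ whose
values along $[1,g]$ all avoid $E_j$. It is a function of $E_j$. For two
independent points of $X_\pi$, the $2(2^j+1)$ values along $[1,g]$ fall in
distinct intervals with probability tending to $1$ as $N\to\infty$. So the
mean of $q_g$ tends to $(1-\delta)^{2^j+1}$ and its variance tends to $0$.
In the same way, the Gaussian measure of $E_j$ tends to $\delta$ in
probability.

We can therefore fix $E_j$ of measure at most $2\cdot2^{-j/2}$ such that
$q_g\leq2\exp(-2^{j/2})$ for all $g$ of length $2^j$. Let
$E=\bigcup_{j\geq j_0}E_j$ with $j_0$ large. Then
$p_n\leq2\exp(-2^{j/2})$ whenever $n\geq2^j$ and $j\geq j_0$.
\end{proof}

Fix such a set $E$. Let $\bar C(x)$ be $C(x)$ together with its neighbors.
Let $y(x)$ consist of $C(x)$ and the values $\xi(\pi(g)v)(x)$ for
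$g\in\bar C(x)$. Denote by $(Y,\nu)$ the space of these data with the law
of $y(x)$, and by $C_y$, $\bar C_y$ the sets recorded in $y$. If
$g\in C(x)$, then $y(g^{-1}x)$ is the translate $g^{-1}y(x)$. Relating $y$
to $g^{-1}y$ for $g\in C_y$ thus defines a measure preserving equivalence
relation $S$ on $Y$. Since the recorded values are distinct, the class of
$y$ is in bijection with $C_y$.

A \emph{bundle} is a measurable field $(W_y)_{y\in Y}$ of separable real
Hilbert spaces, with orthogonal maps $W_y\to W_{g^{-1}y}$ for $g\in C_y$
that are compatible with composition. Maps between bundles are measurable
fields of operators that commute with these. A representation $\sigma$
gives the constant bundle $H_\sigma$, with maps $\sigma(g^{-1})$. For
$1\leq m\leq\infty$, let $\Lambda^m$ be the sum of $m$ copies of the bundle
$\ell^2(C_y)$, with its standard basis $e_{g,i}$ and with translations as
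maps.

The bounded self-maps of $\Lambda^\infty$ are the real elements of the von
Neumann algebra $L(S)\bar\otimes B(\ell^2)$. Its center consists of the
bounded $S$-invariant functions, and
\[
\Tr(P)=\int\sum_i\langle P_ye_{1,i},e_{1,i}\rangle\,d\nu(y)
\]
is a trace on it \cite{FM}. Suppose that a bundle $W$ is isomorphic to the
range of a projection $P$ on $\Lambda^\infty$. For an $S$-invariant set
$A$ put $\dim_AW=\Tr(1_AP)$. This is independent of the embedding and
additive on direct sums. Call $W$ \emph{full} if it embeds in
$\Lambda^\infty$ and $\dim_AW=\infty$ whenever $\nu(A)>0$.

\begin{lema}\label{full}
Every full bundle is isomorphic to $\Lambda^\infty$.
\end{lema}

\begin{proof}
This is the comparison of projections; we check that it works over $\R$.
Let $W\subset\Lambda^\infty$ be full, and take a maximal partial isometry
from $\Lambda^1$ to $W$. Let $P$ and $Q$ be the projections onto the parts
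of $\Lambda^1$ and of $W$ that it leaves unused. The used part has finite
dimension, so $Q_y\neq0$ almost everywhere. If $P\neq0$, the description
of the center gives an element $T$ of the complex algebra with
$QTP\neq0$. Replacing $T$ by its real or imaginary part, we may take it
real. The polar part of $QTP$ then contradicts maximality.

So $\Lambda^1$ embeds in $W$. Its complement is again full, and by
iteration $\Lambda^\infty$ embeds in $W$. The Schr\"oder--Bernstein
argument for projections finishes the proof.
\end{proof}

\begin{lema}\label{span}
Let $\sigma$ be a nonzero tempered representation.
\begin{enumerate}
\item For $w_1,\dots,w_m\in H_\sigma$, the closed span of
$\{\sigma(g)w_i:g\in C_y,\ i\leq m\}$ is a bundle that embeds in
$\Lambda^m$.
\item The bundle $H_\sigma$ is full.
\end{enumerate}
\end{lema}

\begin{proof}
Let $(w_i)$ be a sequence of $m\leq\infty$ vectors with
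$\sum\|w_i\|^2<\infty$. Define $T_y$ on finite combinations of basis
vectors of $\Lambda^m_y$ by $T_ye_{g,i}=\sigma(g)w_i$. For any
$u\in H_\sigma$, Fact \ref{tempered}(1) gives
\[
\int\sum_i\sum_{g\in C_y}\langle\sigma(g)w_i,u\rangle^2\,d\nu(y)
\leq\|u\|^2\sum_i\|w_i\|^2\sum_np_n(n+1)^2<\infty .
\]
So $u$ is almost surely in the domain of $T_y^*$. Letting $u$ range over a
countable dense set, we see that $T_y$ is almost surely closable. Let $Q$
be the projection onto the kernel of its closure. Polar decomposition
identifies the closed range of $T$, as a bundle, with the range of $1-Q$ in
$\Lambda^m$. This proves (1). If the $w_i$ have dense span, it also shows
that $H_\sigma$ embeds in $\Lambda^\infty$.

To compute the dimension we may replace $\sigma$ by $\sigma\oplus\sigma$.
Fix a finite $m$, and choose $n$ with
$m^2\sum_{k>n}p_k(k+1)^2\leq1/2$. Choose $g_1,\dots,g_m$ with
$|g_ig_j^{-1}|>n$ for $i\neq j$. By Fact \ref{tempered}(2) there is a unit
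vector $w$ such that the vectors $w_i=\sigma(g_i)w$ satisfy
\[
\sum_{i,j\leq m}\ \sum_{|g|\leq n}
\big(\langle\sigma(g)w_j,w_i\rangle-\delta_{g,1}\delta_{i,j}\big)^2
\leq1/2 .
\]
Use these vectors to define $T$ and $Q$. The range of $T_y^*$ is
orthogonal to the range of $Q_y$, so
$Q_ye_{1,i}=Q_y(e_{1,i}-T_y^*w_i)$. Therefore
\[
\Tr(Q)\leq\int\sum_i\|e_{1,i}-T_y^*w_i\|^2\,d\nu(y)\leq1 .
\]
It follows that $\dim_AH_\sigma\geq m\nu(A)-1$, and $m$ was arbitrary.
\end{proof}

\begin{prop}\label{absorb}
If $\pi$ and $\sigma$ are nonzero tempered representations, then
$X_\pi\approx X_{\pi\oplus\sigma}$.
\end{prop}

\begin{proof}
Let $V_y$ be the closed span of $\{\pi(g)v:g\in\bar C_y\}$, and let
$W_y=H_\pi\ominus V_y$. Lemma \ref{span}(1), applied to the vectors
$\pi(s)v$ with $|s|\leq1$, shows that $V$ embeds in $\Lambda^{2r+1}$. By
Lemma \ref{span}(2), both $W$ and $W\oplus H_\sigma$ are full. By Lemma
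\ref{full} they are isomorphic.

We next describe $X_\pi$ over $Y$. The data $y(x)$ can be revealed by a
breadth first search, in which the next vertex to be examined is
determined by the values already seen. After finitely many steps, the
conditional law of $\xi$ is Gaussian, and its covariance is the projection
onto the orthogonal complement of the vectors examined. By martingale
convergence, applied to characteristic functions, the conditional law
given $y$ is Gaussian with covariance the projection onto $W_y$.

So, given $y$, the process $\xi(w)-\E(\xi(w)\mid y)$ is the standard
Gaussian process of $W_y$, evaluated at the projection of $w$. Together
with $y$ it determines $x$. This identifies $X_\pi$ with the space fibered
over $Y$ whose fiber at $y$ is the Gaussian space of $W_y$. On the event
$\{g\in C(x)\}$, the data $y(x)$ and $y(g^{-1}x)$ determine each other.
Hence on this event $x\mapsto g^{-1}x$ acts on the fibers through the
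bundle map $W_y\to W_{g^{-1}y}$.

The same description applies to $X_{\pi\oplus\sigma}=X_\pi\times X_\sigma$,
with the same $Y$ and the bundle $W\oplus H_\sigma$. The isomorphism of
bundles thus induces, fiber by fiber, an isomorphism of probability spaces
$\Psi\colon X_\pi\to X_{\pi\oplus\sigma}$ such that
$\Psi(g^{-1}x)=g^{-1}\Psi(x)$ whenever $g\in C(x)$. The probability that
$g\notin C(x)$ is at most $|g|+1$ times the Gaussian measure of $E$, which
is arbitrarily small by Lemma \ref{cuts}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gauss}]
If $\pi$ is tempered, two applications of Proposition \ref{absorb} give
$X_\pi\approx X_{\pi\oplus\lambda}\approx X_\lambda\cong B_\infty$. With
Theorem \ref{main}, this shows that (1) implies (2). By Lemma \ref{ultra},
(2) implies (3).

Assume (3). Then $M_{X_\pi}$ embeds in an ultrapower of $M_{B_\infty}$,
that is, $X_\pi$ is weakly contained in $B_\infty$. Weak containment passes
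to the representations on functions of mean zero \cite[Section 10]{Ke}.
For $B_\infty$ this representation is a multiple of $\lambda$, and for
$X_\pi$ it contains $\pi$. So $\pi$ is tempered.
\end{proof}

\begin{rema}
Let $s$ be a free generator. The representation
$\ell^2(\Gamma/\langle s\rangle)$ is tempered, so
$[0,1]^{\Gamma/\langle s\rangle}$ gives a model of $T_B$. This action is
not mixing; indeed $s$ does not even act ergodically.
\end{rema}

\section{Quantifiers and omitting types}

For a single automorphism, completeness comes together with quantifier
elimination \cite{BH}. The next proposition shows that this is not so
here. It also shows that Theorem \ref{main} is not a formal consequence of
the agreement of existential theories. The proof uses the factor map of
Ornstein and Weiss \cite{OW2}.

\begin{prop}
\begin{enumerate}
\item $T_B$ is not model complete.
\item If $X$ is an existentially closed action of $\Gamma$, then $X$ and
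$X\times B_\infty$ satisfy the same existential sentences but are not
elementarily equivalent.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X$ be any action, and give $\Z/2$ the uniform measure. Let $M$ be the
structure of $X\times(\Z/2)^\Gamma$. Let $N\subset M$ consist of the events
invariant under the flip $\omega\mapsto\omega+1$. The sums
$\omega(g)+\omega(sg)$, for $g\in\Gamma$ and $s$ a free generator, are
independent and determine $\omega$ up to the flip. So $N$ is the structure
of $X\times B_{r\log2}$.

Put $c=\{\omega(1)=1\}$ and $c_s=c\triangle s^{-1}c\in N$. Consider the
formula
\[
\varphi\big((c_s)_s\big)=\inf_d\ \max_s\
\mu\big(d\triangle s^{-1}d\triangle c_s\big).
\]
Its value in $M$ is $0$. For $d\in N$, the flip sends $c\triangle d$ to
its complement. The $\pm1$-valued function of $c\triangle d$ is therefore
orthogonal to $L^2(X)$. On the orthogonal complement of $L^2(X)$ the group
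acts by a multiple of $\lambda$, which has no almost invariant vectors. So
$c\triangle d$ cannot be almost invariant, and $\varphi$ is positive in
$N$.

Taking $X$ to be a point proves (1). Now let $X$ be existentially closed.
It satisfies the same existential sentences as each of its extensions. For
any events $c_s$ of $X$, the equations $d\triangle s^{-1}d=c_s$ have a
solution in a skew product $X\times\Z/2$, because $\Gamma$ is free. So
$\varphi$ vanishes identically on $M_X$, while it does not on $N$. Finally
$X\times B_{r\log2}\approx X\times B_\infty$ by Theorem \ref{main}.
\end{proof}

In \cite{BH}, entropy is used to omit every nonalgebraic type. We obtain a
counterpart over the empty set. It rests on the fact that Bernoulli shifts
over sofic groups have completely positive outer Rokhlin entropy
\cite{Kerr,Se2}. This means that for each event $a$ with $0<\mu(a)<1$
there is $\eta>0$ such that $a$ lies in no factor generated by a partition
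of Shannon entropy less than $\eta$.

\begin{prop}
The only principal $1$-types of $T_B$ are those of the empty event and of
the full event. In particular $T_B$ has no prime model.
\end{prop}

\begin{proof}
A principal type is realized in every model, hence in $B_h$ for every
$h>0$. Let $a$ realize it in $B_1$, and let $a'$ realize it in $B_h$, where
$h<\log2$. The action $B_h$ is generated by a single event $b'$ of entropy
$h$. Given $\delta>0$, there is a term $t$ with
$\mu(a'\triangle t(b'))<\delta$. Since $a$ and $a'$ have the same type,
$B_1$ has an event $b$ of entropy less than $2h$ with
$\mu(a\triangle t(b))<\delta$. Then $a$ lies in the factor generated by
$b$ and $a\triangle t(b)$. The partition generated by these two events has
arbitrarily small entropy when $h$ and $\delta$ are small. So
$\mu(a)\in\{0,1\}$.

A prime model would realize only principal types, whereas every model of
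$T_B$ is atomless.
\end{proof}

\section{General groups}

Let $\Gamma$ again be any countably infinite group. We show that an action
which is not approximable is isolated, up to isomorphism, among ergodic
actions. For Kazhdan groups, an argument of this kind is due to Hjorth
\cite{Hj}.

\begin{prop}\label{isolated}
Let $X$ be a free ergodic action that is not approximable. There are $F$
and $\epsilon$ such that every ergodic action that is
$(F,\epsilon)$-conjugate to $X$ is isomorphic to $X$.
\end{prop}

\begin{proof}
Choose $F$ and $\epsilon$ for which Lemma \ref{equiv}(3) fails. Use the
$(F,\epsilon)$-conjugacy to place the two actions on the same space, and
call them $\alpha$ and $\beta$, where $\alpha$ is the action on $X$. The
pairs $(x,\alpha_gx)$ such that $\alpha_gx=\beta_gx$ form an
$(F,\epsilon)$-large subrelation. It agrees with the orbit relation of
$\alpha$ on some set $A$ of positive measure. By freeness,
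$\alpha_gx=\beta_gx$ whenever $x$ and $\alpha_gx$ lie in $A$.

It follows that $\psi(\alpha_gx)=\beta_gx$, for $x\in A$ and $g\in\Gamma$,
is a well defined equivariant map. Its domain is conull because $\alpha$
is ergodic. The measure $\psi_*\mu$ is $\beta$-invariant and absolutely
continuous, so it equals $\mu$. Since $\psi$ is the identity on $A$, we
get $\psi^{-1}(A)=A$. Thus $\psi$ is injective over $A$. By equivariance
and the ergodicity of $\beta$, it is an isomorphism.
\end{proof}

\begin{theo}\label{dichotomy}
For every countably infinite group $\Gamma$, exactly one of the following
holds.
\begin{enumerate}
\item The Bernoulli shifts are approximable. Then they are all
approximately conjugate and elementarily equivalent.
\item No Bernoulli shift is approximable. Then two Bernoulli shifts are
approximately conjugate only if they are isomorphic. If $\Gamma$ is sofic,
base entropy is a complete invariant of approximate conjugacy.
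\end{enumerate}
\end{theo}

\begin{proof}
Combine Proposition \ref{examples}, Theorem \ref{main}, Proposition
\ref{isolated} and Fact \ref{facts}.
\end{proof}

Case (2) is known to occur in two ways. Gaboriau and Tucker-Drob \cite{GT}
show that an action of a product of two infinite finitely generated groups
is not approximable if one factor acts strongly ergodically and the other
ergodically. This applies to Bernoulli shifts over $\F_2\times\Z$.

Also, no free ergodic action $Z$ of a Kazhdan group is approximable. To
see this, let $\Gamma$ act on the space of pairs $(z,C)$, where $C$ is an
$S$-class in $\Gamma z$, by $g(z,C)=(gz,C)$. The indicator of
$\{(z,[z]_S):z\in Z\}$ is a unit vector in $L^2$, and it is almost
invariant when $S$ is large. So there is a nonzero invariant vector $f$.
For small $c>0$ the set $A=\{z:|f(z,[z]_S)|>c\}$ is $S$-invariant, has
positive measure, and has $n_A<\infty$. Hence $S$ is not thin.

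\begin{coro}
The $2$-shift and the $3$-shift are approximately conjugate over $\F_2$,
but not over $\F_2\times\Z$ or $\mathrm{SL}_3(\Z)$.
\end{coro}

We end with some questions. Theorem \ref{dichotomy} settles approximate
conjugacy, but in case (2) it does not decide elementary equivalence. A
positive answer to the first question would need a method other than
perturbing the action.

\begin{ques}
Are all Bernoulli shifts over $\mathrm{SL}_3(\Z)$, or over
$\F_2\times\Z$, elementarily equivalent?
\end{ques}

The proof of Theorem \ref{gauss} gives a positive answer to the next
question for Gaussian actions.

\begin{ques}
Is every free action of $\F_r$ that is weakly contained in the Bernoulli
shifts a model of $T_B$?
\end{ques}

\begin{ques}
Is $T_B$ stable? Is it decidable?
\end{ques}

\end{document}
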